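\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}

\def\id{\mathop{\rm id}\nolimits}
\def\ev{\mathop{\rm ev}\nolimits}
\def\Real{\mathop{\rm Re}\nolimits}
\def\Imag{\mathop{\rm Im}\nolimits}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\title{The Dirac--dual Dirac method has a converse}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $G$ be a countable discrete group with Dirac morphism
$\alpha\in KK^G(P,\mathbb C)$. We prove that the full assembly map
\begin{center}
$K^{\rm top}_*(G,D)\to K_*(D\rtimes G)$
\end{center}

\noindent
is an isomorphism for every separable $G$-$C^*$-algebra $D$ if and only if
$\alpha$ is invertible in equivariant $E$-theory. We also prove that the
reduced assembly map has a left inverse which is natural in $D$ if and only
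if $\alpha$ has a left inverse in $KK^G$. In particular, every group which
satisfies the Baum--Connes conjecture with coefficients has a
$\gamma$-element.
\end{abstract}

\section{Introduction}\label{s1}

Kasparov invented the Dirac--dual Dirac method in his work on the Novikov
conjecture, \cite{K}, and it has since been the main tool for the study of
the Baum--Connes conjecture, \cite{BCH}. In the form given to it by Meyer and
Nest, \cite{MN}, it starts from a \emph{Dirac morphism}
$\alpha\in KK^G(P,\mathbb C)$, which exists for every countable group $G$ and
induces the full and the reduced assembly maps
$$
\mu : K_*^{\rm top}(G,D)\to K_*(D\rtimes G),\qquad
\mu_r : K_*^{\rm top}(G,D)\to K_*(D\rtimes_r G)
$$
for all coefficient algebras $D$. A \emph{dual Dirac morphism} is an element
$\beta\in KK^G(\mathbb C,P)$ with $\beta\circ\alpha=1_P$, and
$\gamma=\alpha\circ\beta$ is then the \emph{$\gamma$-element} of $G$. The
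method consists of two implications. If $\beta$ exists, the assembly maps are
naturally split injective. If $\alpha$ is invertible, a property known as the
strong Baum--Connes conjecture, they are isomorphisms. For $\mu$ it is enough
that $\alpha$ is invertible in the equivariant $E$-theory $E^G$ of \cite{GHT}.

These hypotheses ask for bivariant classes, while the conclusions speak only
of $K$-groups, and the question is whether the implications can be reversed.
Our two theorems give a positive answer. The first says that
\begin{equation}\label{first}
\mu \text{ is an isomorphism for all } D
\quad\Longleftrightarrow\quad \alpha \text{ is invertible in } E^G,
\end{equation}
and the second that
\begin{equation}\label{second}
\mu_r \text{ has a natural left inverse}
\quad\Longleftrightarrow\quad G \text{ has a dual Dirac morphism in } KK^G.
\end{equation}
No exactness or finiteness condition is imposed on $G$. By (\ref{second}),
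the Baum--Connes conjecture with coefficients implies the existence of a
$\gamma$-element.

Here is the idea. We describe a $G$-algebra $A$ by generators $a_i$ and norm
inequalities. For any finite set of inequalities we construct a coefficient
algebra, with distinguished elements $b_i$ in its crossed product, such that
a linear pencil $1-\sum_i X_ib_i$ can only be invertible when the tuple $X$
is similar to one which satisfies the inequalities. The coefficient algebra
is designed so that, apart from constants, all $K_1$-classes and all
homotopies between them are represented by such pencils. When $A$ is a
suspension, the generators themselves give a pencil. If its class vanishes,
we obtain a null-homotopy of the generators. If we apply a natural
transformation to its class, we obtain an approximate representation of $A$,
and these approximate representations fit together to an asymptotic
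homomorphism.

Dual Dirac morphisms have so far been obtained from geometric properties of
the group, see \cite{K}, \cite{HK}, \cite{KS} and \cite{Tu}. The closest
earlier result known to us is due to Emerson and Meyer, \cite{EM}. They showed
that a torsion-free group with a finite-dimensional classifying space has a
dual Dirac morphism exactly when its coarse co-assembly map is an
isomorphism. That criterion concerns a different map, defined by the stable
Higson corona, whereas (\ref{second}) involves only the assembly map itself.

In (\ref{first}) one cannot replace $\mu$ by $\mu_r$. An infinite hyperbolic
group with property (T) satisfies the Baum--Connes conjecture with
coefficients by Lafforgue's theorem, \cite{L}, but its Kazhdan projection
prevents $\mu$ from being surjective. Note also that (\ref{first}) is a
statement about $E^G$. We do not know whether its conditions force $\alpha$
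to be invertible in $KK^G$.

\section{Standing notation and terminology}\label{s2}

Throughout, $G$ is a countable discrete group and a \emph{$G$-algebra} is a
separable $C^*$-algebra with an action of $G$. The symbols $\otimes$ and
$\rtimes$ stand for the maximal tensor product and the full crossed product,
and $u_g$, $g\in G$, are the canonical unitaries. We write $B^+$ for $B$ with
a unit adjoined. Set $S=C_0(0,1)$, with the trivial action; a
\emph{suspension} is a $G$-algebra of the form $S\otimes A$. By $y>0$ we mean
that $y$ is positive and invertible.

Let $\mathbb K$ denote the compact operators with the trivial action, and
$\mathbb K_G$ the compact operators on $\ell^2(G)$, with matrix units
$e_{g,h}$ and the action $k(e_{g,h})=e_{kg,kh}$. The formula
\begin{equation}\label{corner}
yu_g\mapsto (y\otimes e_{1,g})u_g
\end{equation}
identifies $B\rtimes G$ with a full corner of $(B\otimes\mathbb K_G)\rtimes G$,
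and likewise for reduced crossed products. On $K$-theory this is the
isomorphism given by the two equivariant embeddings of $B$ and
$B\otimes\mathbb K_G$ into $B\otimes\mathbb K(\mathbb C\oplus\ell^2(G))$.

We use the following properties of the Dirac morphism, \cite{MN}.
\begin{enumerate}
\item[(k1)] The restriction of $\alpha$ to every finite subgroup is
invertible. An element of $KK^G(P,P)$ whose restrictions to all finite
subgroups are invertible is itself invertible.
\item[(k2)] There are natural isomorphisms
$K_*^{\rm top}(G,D)=K_*((P\otimes D)\rtimes G)=K_*((P\otimes D)\rtimes_r G)$,
under which $\mu$ and $\mu_r$ are induced by $\alpha\otimes 1_D$.
\item[(k3)] $P$ belongs to the localising subcategory of $KK^G$ generated by
the algebras induced from actions of finite subgroups on type I algebras.
\end{enumerate}
From Chapters 6 and 7 of \cite{GHT} we need the following.
\begin{enumerate}
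\item[(e1)] $E^G$ is homotopy invariant, stable and half-exact in both
variables, so that it receives a functor from $KK^G$. For every $D$ the
functor $A\mapsto K_*((A\otimes D)\rtimes G)$ factors through $E^G$.
\item[(e2)] If $A=\varinjlim A_n$, there is an exact sequence
$$
0\to{\varprojlim}^1E^G(S\otimes A_n,B)\to E^G(A,B)\to
\varprojlim E^G(A_n,B)\to 0 .
$$
\end{enumerate}

\begin{lem}\label{nuclear}
$P$ can be chosen such that $P\rtimes_r G$ is nuclear.
\end{lem}
\begin{proof}
Consider the objects of $KK^G$ which are isomorphic to a $G$-algebra with
nuclear reduced crossed product. This class contains the generators in (k3)
and is closed under suspensions and countable direct sums. After
stabilization by $\mathbb K\otimes\mathbb K_G$, every element of
$KK^G_1(A,B)$ is the class of an extension of $A$ by $B$ with an equivariant
completely positive contractive section, \cite{T}. Such an extension gives an
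exact triangle, and it remains exact when we take reduced crossed products.
Since nuclearity passes to extensions, the class is closed under cones. By
(k3) it contains $P$.
\end{proof}

Fix a sequence $g_1,g_2,\dots$ in $G$ such that $g_{2j}=g_{2j-1}^{-1}$ and
every element of $G$ occurs infinitely often among the $g_{2j-1}$. A
\emph{tuple in $B$} is a sequence $X=(X_i)_{i\geq 1}$ with $X_i\in Bu_{g_i}$.
A path of tuples is required to be continuous in each coordinate. A tuple $a$
in $A$ is \emph{generating} when $a_{2j}=a_{2j-1}^*$ for all $j$, and
$\{a_i:g_i=g\}$ is a dense subset of the unit ball of $Au_g$ for all $g$.
Every $G$-algebra has a generating tuple.

Polynomials are in non-commuting variables $z_1,z_2,\dots$. For a word
$w=i_1\cdots i_k$ we put $X^w=X_{i_1}\cdots X_{i_k}$ and
$u_w=u_{g_{i_1}}\cdots u_{g_{i_k}}$, and we call $g_{i_1}\cdots g_{i_k}$ the
\emph{$G$-degree} of $z^w$. For $x\in B$ and $d\in D$ set
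$$
xu_g\boxtimes du_g=(x\otimes d)u_g\in(B\otimes D)\rtimes G .
$$
Then $(X\boxtimes Y)(X'\boxtimes Y')=XX'\boxtimes YY'$ whenever the left-hand
side is defined. A \emph{graded polynomial over $B$} is a finite sum
$h=\sum_wh_wz^w$ with $h_w\in Bu_w$, and its value at a tuple $Y$ in a unital
$G$-algebra is $h(Y)=\sum_wh_w\boxtimes Y^w$.

A \emph{test} $t=(D,b)$ consists of a unital $G$-algebra $D$ and a tuple
$b_i=d_iu_{g_i}$ in $D$ with only finitely many non-zero terms, together with
a $G$-invariant character $\chi$ of $D$ which annihilates every $d_i$. The
\emph{pencil} of a tuple $X$ in $B$ is
$$
\ell_t(X)=1-\sum_iX_i\boxtimes b_i\in(B^+\otimes D)\rtimes G .
$$
We write $t'\geq t$ when there is a unital equivariant $*$-homomorphism
$D'\to D$ which takes $b'$ to $b$. The direct sum of two tests dominates both.

\section{The central construction}\label{s3}

Fix a test $t=(D,b)$. We are going to build a coefficient algebra $D_t$ whose
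$K$-theory only sees polynomials in the $b_i$, and not their adjoints.

Let $C$ be the smallest $G$-invariant subalgebra of $D\otimes\mathbb K_G$
which contains $1\otimes e_{1,1}$ and all the elements $d_i\otimes e_{1,g_i}$.
It is in general not self-adjoint. A completely positive contraction $\Psi$
from $D\otimes\mathbb K_G$ to a $C^*$-algebra will be called \emph{modular}
when
$$
\Psi(yc)=\Psi(y)\Psi(c),\qquad y\in D\otimes\mathbb K_G,\ c\in C .
$$
Let $\Phi$ be the direct sum of all modular maps into $\mathbb B(\ell^2)$, and
let $D_t$ be the $C^*$-algebra generated by its range. Then $D_t$ is
separable, and every modular map is the composition of $\Phi$ with a unique
$*$-homomorphism defined on $D_t$. In particular $G$ acts on $D_t$ in such a
way that $\Phi$ is equivariant. The elements $p_g=\Phi(1\otimes e_{g,g})$ are
orthogonal projections, and $\Phi(d\otimes e_{g,h})\in p_gD_tp_h$. The
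universal property gives equivariant $*$-homomorphisms
\begin{enumerate}
\item[(h1)] $\varepsilon:D_t\to D\otimes\mathbb K_G$, from the identity map,
\item[(h2)] $\kappa:D_t\to c_0(G)$, from the modular map
$d\otimes e_{g,h}\mapsto\chi(d)\delta_{g,h}1_{\{g\}}$, and
\item[(h3)] $D_{t'}\to D_t$, whenever $t'\geq t$.
\end{enumerate}

For a $G$-algebra $B$ set
$$
R(B)=p_1\left((B\otimes D_t)\rtimes G\right)p_1 .
$$
This is a full corner, so $K_1(R(B))=K_1((B\otimes D_t)\rtimes G)$. By
composing (\ref{corner}) with the map induced by $\id_B\otimes\Phi$ we get a
completely positive contraction
$$
\Phi_B:(B\otimes D)\rtimes G\to R(B),\qquad
\Phi_B\left((x\otimes d)u_g\right)=\left(x\otimes\Phi(d\otimes e_{1,g})\right)u_g ,
$$
which is unital when $B$ is. Its range generates $R(B)$. Indeed, $R(B)$ is
spanned by products
$x\otimes\Phi(d'_1\otimes e_{1,h_1})\cdots\Phi(d'_k\otimes e_{h_{k-1},h_k})u_{h_k}$,
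and these become products of elements from the range when we insert
$u_{h_j}u_{h_j}^*$ between the factors. The values $h(b)$ of the graded
polynomials over $B$ form an algebra, and modularity shows that
\begin{equation}\label{mod}
\Phi_B\left(y\,h(b)\right)=\Phi_B(y)\Phi_B\left(h(b)\right),\qquad
y\in(B\otimes D)\rtimes G .
\end{equation}
Let $O(B)\subseteq R(B)$ be the closure of the set of all $\Phi_B(h(b))$. By
(\ref{mod}) it is a Banach algebra. The point of the construction is that
compressions to invariant subspaces are again representations.

\begin{lem}\label{compress}
Let $B$ be unital, let $\pi$ be a unital representation of $R(B)$, and let
$M\neq 0$ be a closed subspace which is invariant under $\pi(O(B))$, with
projection $P_M$. There is then a unital representation $\pi_M$ of $R(B)$ on
$M$ such that
$$
\pi_M(y)=P_M\pi(y)|_M
$$
for all $y$ in the closure of the range of $\Phi_B$.
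\end{lem}
\begin{proof}
As $R(B)$ is a corner, there is a non-degenerate representation of
$(B\otimes D_t)\rtimes G$ on a Hilbert space $H$ whose restriction to $p_1H$
is $\pi$. We suppress it from the notation. Set
$M'=\bigoplus_gu_gM\subseteq\bigoplus_gp_gH$. This subspace reduces $B$, the
$u_g$ and the $p_g$. The operator $\Phi(d_i\otimes e_{1,g_i})$ vanishes on
$u_gM$ unless $g=g_i$, and it maps $u_{g_i}M$ onto
$\Phi_B(b_i)M\subseteq M$. Hence $M'$ is invariant under $\Phi(C)$. It
follows that the compression $\Psi=P_{M'}\Phi(\cdot)|_{M'}$ is modular. Since
$\Psi$ is equivariant and its range commutes with $B$, it gives a covariant
representation of $B\otimes D_t$ on $M'$. Let $\pi_M$ be the resulting
representation of $R(B)$ on $p_1M'=M$.
\end{proof}

\begin{lem}\label{inverse}
Let $B$ be unital. If $q\in O(B)$ is invertible in $R(B)$, then
$q^{-1}\in O(B)$.
\end{lem}
\begin{proof}
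Let $\omega$ be a non-zero bounded functional on $R(B)$ which vanishes on
$O(B)$. Write $\omega=\langle\pi(\cdot)\xi,\zeta\rangle$ for a unital
representation $\pi$, and let $M$ be the closure of $\pi(O(B))\xi$. Then
$\xi\in M$ and $\zeta\perp M$. The operator $\pi(q)|_M=\pi_M(q)$ is invertible
on $M$, so $\pi(q^{-1})\xi\in M$ and $\omega(q^{-1})=0$. Now apply the
Hahn--Banach theorem.
\end{proof}

The next lemma is an analogue of the Devinatz--Widom criterion for
invertibility of Toeplitz operators, cf. \cite{D}.

\begin{lem}\label{accretive}
Let $B$ be unital, and let $y$ be an element in the range of $\Phi_B$ which
is invertible in $R(B)$. There is an invertible $q\in O(B)$ such that
$\Real(yq)>0$.
\end{lem}
\begin{proof}
Assume that the real subspace $\{\Real(yq):q\in O(B)\}$ does not meet the open
cone of positive invertible elements. Then some state $\omega$ of $R(B)$
vanishes on it, and since $O(B)$ is a complex space, $\omega(yq)=0$ for all
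$q\in O(B)$. Let $(\pi,\xi)$ be the GNS representation of $\omega$ and $M$
the closure of $\pi(O(B))\xi$. The range of $\pi_M(y)=P_M\pi(y)|_M$ is
orthogonal to $\xi\in M$, which is impossible since $y$ is invertible. So
$\Real(yq)>0$ for some $q\in O(B)$. Then $yq$ is invertible in $R(B)$, and
$q$ is invertible in $O(B)$ by Lemma \ref{inverse}.
\end{proof}

\begin{lem}\label{oka}
The inclusion induces an isomorphism $K_1(O(B))\to K_1(R(B))$ for every
$G$-algebra $B$.
\end{lem}
\begin{proof}
Both $O$ and $R$ turn $0\to B\to B^+\to\mathbb C\to 0$ into a split
extension, so we may assume that $B$ is unital. Let $V$ be the range of
$\Phi_B$. We use Higman's linearization, \cite{Hi}: an element $y+vv'$ is
invertible if and only if
$\left(\begin{smallmatrix}y&v\\-v'&1\end{smallmatrix}\right)$ is, and the two
then have the same $K_1$-class. By repeating this step, an invertible matrix
which is a sum of products of matrices over $V$ is replaced by an invertible
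matrix over $V$.

Since $V$ is self-adjoint and generates $R(B)$, every element of $K_1(R(B))$
is therefore the class of an invertible $y\in M_N(V)$. Lemma \ref{accretive},
applied to $M_N(B)$, gives an invertible $q\in M_N(O(B))$ with $\Real(yq)>0$.
The segment from $yq$ to $1$ consists of invertibles, so $[y]=-[q]$. This
proves surjectivity.

Consider next an element of the kernel. We can represent it by an invertible
$q\in M_N(O(B)\cap V)$ which is connected to $1$ by a path of invertibles in
$M_N(R(B))$. After a small perturbation the path has the form
$$
s\mapsto(1-s)q+s+\sum_jv_{j,1}(s)\cdots v_{j,k_j}(s),
$$
where every $v_{j,l}$ is in the algebraic tensor product of $C_0(0,1)$ and
$M_N(V)$. When we linearize this expression, all new off-diagonal entries
vanish at $s=0$ and $s=1$. So we get a path $(y_s)$ of invertible matrices
with $y_0=q\oplus 1$ and $y_1=1$, which lies in the range of $\Phi_{B'}$ for
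$B'=C([0,1],M_{N'}(B))$. Lemma \ref{accretive}, applied to $B'$, gives a path
$(q_s)$ of invertibles in $M_{N'}(O(B))$ with $\Real(y_sq_s)>0$. The elements
$(q\oplus 1)q_0$ and $q_1$ belong to $M_{N'}(O(B))$ and have positive
invertible real parts. By Lemma \ref{inverse} the segments which join them to
$1$ consist of invertibles in $M_{N'}(O(B))$. Hence $[q]=-[q_0]=-[q_1]=0$ in
$K_1(O(B))$.
\end{proof}

\section{Laying the groundwork}\label{s4}

We first show that polynomials can be traded for pencils. This is a graded
form of the usual companion matrix realization. Let
$$
h=1-\sum_{1\leq|w|\leq k}h_wz^w,\qquad h_w\in Bu_w ,
$$
be a polynomial in $z_1,\dots,z_m$, and let $W$ be the set of words of length
less than $k$ in the letters $1,\dots,m$. Given $e\in B$ we define a tuple
$r(h,e)$ in $M_W(B)$ by $r_i=c_i+n_i$ for $i\leq m$, and $r_i=0$ for $i>m$,
where the only non-zero entries of $c_i$ and $n_i$ are
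$$
(c_i)_{\emptyset,w}=h_{iw}u_w^*,\qquad (n_i)_{iw,w}=eu_{g_i}.
$$
Let $eu$ denote the tuple $(eu_{g_i})$, and let $h^e$ be the polynomial
obtained from $h$ by replacing each $h_{iw}$ with $h_{iw}u_w^*(eu)^w$. Note
that $h^e=h$ if $e$ is a unit for $B$ or if $h$ is linear, and that the
coefficients of $h^e$ converge to those of $h$ when $e$ runs through an
approximate unit.

\begin{lem}\label{real}
For every tuple $Y$ in a unital $G$-algebra, the matrix
$1-\sum_ir_i\boxtimes Y_i$ is the product of an upper triangular matrix with
diagonal $(h^e(Y),1,\dots,1)$ and a unipotent lower triangular matrix. All
entries of both are values at $Y$ of graded polynomials over $B^+$.
\end{lem}
\begin{proof}
Order $W$ by length. The matrix $L=1-\sum_in_i\boxtimes Y_i$ is unipotent and
lower triangular, and the first column of $L^{-1}$ is
$((eu)^w\boxtimes Y^w)_{w\in W}$. We have
$$
1-\sum_ir_i\boxtimes Y_i=\Bigl(1-\sum_i(c_i\boxtimes Y_i)L^{-1}\Bigr)L .
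$$
The first factor differs from $1$ only in the first row, and its upper left
entry is $1-\sum_{i,w}h_{iw}u_w^*(eu)^w\boxtimes Y^{iw}=h^e(Y)$.
\end{proof}

Let $t$ be a test. We say that a tuple $X$ in $M_N(B)$ is
\emph{$t$-admissible} when $\Phi_{B^+}(\ell_t(X))$ is invertible in
$M_N(R(B^+))$, and we denote the class of this element by
$$
[X]_t\in K_1((B\otimes D_t)\rtimes G).
$$
The homomorphism $\varepsilon$ takes $\Phi_{B^+}(\ell_t(X))$ to $\ell_t(X)$,
so the pencil of an admissible tuple is invertible. If $t'\geq t$, a
$t'$-admissible tuple is $t$-admissible, and (h3) takes $[X]_{t'}$ to $[X]_t$.

\begin{lem}\label{normal}
Let $B$ be a $G$-algebra.
\begin{enumerate}
\item[1)] Every element of $K_1((B\otimes D_t)\rtimes G)$ in the kernel of
$\kappa_*$ has the form $[X]_t$.
\item[2)] If $[X]_t=[X']_t$, then $X\oplus 0$ and $X'\oplus 0$ are joined by a
path of $t$-admissible tuples in some $M_N(B)$.
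\end{enumerate}
\end{lem}
\begin{proof}
The map $\kappa$ induces a $*$-homomorphism $R(B^+)\to B^+$ which takes
$\Phi_{B^+}(h(b))$ to the constant term $h_\emptyset$. In particular
$h_\emptyset$ is invertible when $\Phi_{B^+}(h(b))$ is.

1) By Lemma \ref{oka} the given class is represented by an invertible
$\Phi_{B^+}(h(b))$, where $h-1$ is a graded polynomial over some $M_N(B)$. By
assumption $[h_\emptyset]=0$ in $K_1(B)$, so we may replace $h$ by
$h_\emptyset^{-1}h$. Take $X=r(h,e)$ with $e$ far out in an approximate unit,
and apply Lemma \ref{real} and (\ref{mod}).

2) Choose $m$ such that $b_i=0$ for $i>m$. The coordinates with $i>m$ play no
role in admissibility, and can be moved along straight lines. By Lemma
\ref{oka} we may assume, after adding zeros, that $\Phi_{B^+}(\ell_t(X))$ and
$\Phi_{B^+}(\ell_t(X'))$ are joined by a path of invertibles in
$1+M_N(O(B))$. A piecewise linear approximation gives a path of the form
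$\Phi_{B^+}(h_s(b))$, where $(h_s)$ is a continuous path of graded polynomials
of bounded length from $1-\sum_{i\leq m}X_iz_i$ to
$1-\sum_{i\leq m}X_i'z_i$. After dividing by the constant terms we have
$(h_s)_\emptyset=1$. For $e$ far out in an approximate unit, Lemma \ref{real}
shows that $r(h_s,e)$ is admissible for all $s$. Since $h_0$ and $h_1$ are
linear, it also shows that $r(h_0,\lambda e)$ and $r(h_1,\lambda e)$ are
admissible for all $\lambda\in[0,1]$. For $\lambda=0$ their first $m$
coordinates are those of $X\oplus 0$ and $X'\oplus 0$.
\end{proof}

Next we construct tests which enforce a prescribed inequality. Let $F$ be a
separable unital $C^*$-algebra with the trivial action, and let
$f=\sum_wf_wz^w$ be a polynomial with coefficients in $F$. For a tuple $X$ in
$B$ we write
$$
f[X]=\sum_wf_wX^w\in(B^+\otimes F)\rtimes G .
$$
The norm of this element in the full crossed product is $\|f[X]\|$, and its
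norm in the reduced crossed product is $\|f[X]\|_r$. Both are at least
$\|f_\emptyset\|$. Finitely many inequalities $\|f[X]\|<1$ can be combined
into one by taking the direct sum of the polynomials.

The proof of the following lemma is a separation argument of the kind used in
the theory of structured singular values, cf. \cite{BFT}. The conclusion is
related to Paulsen's similarity theorem, \cite{P}.

\begin{lem}\label{scale}
Assume that $\|f_\emptyset\|<1$. There is a test $t_f$ with the following
properties.
\begin{enumerate}
\item[1)] If $\|f[X]\|<1$, then $\ell_{t_f}(X)$ is invertible. If
$\|f[X]\|_r<1$, it is invertible in the reduced crossed product.
\item[2)] Let $t\geq t_f$. For every $t$-admissible tuple $X$ in $M_N(B)$
there is another, $X'$, with $[X']_t=[X]_t$ and $\|f[X']\|<1$.
\item[3)] Let $t\geq t_f$. If two tuples which satisfy $\|f[X]\|<1$ are joined
by a path of $t$-admissible tuples, then they are joined by such a path along
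which the inequality holds.
\end{enumerate}
\end{lem}
\begin{proof}
Let $D_0$ be the universal unital $C^*$-algebra generated by $F$ and
contractions $T_g$, $g\in G$. Let $G$ fix $F$ and permute the $T_g$ by left
translation, and put $T=T_1$. Consider the graded polynomial
$$
h=(1-Tf_\emptyset)^{-1}\Bigl(1-\sum_wTf_wu_wz^w\Bigr)
$$
over $D_0$. Let $t_f$ consist of the algebra $M_W(D_0)\oplus\mathbb C$, the
tuple $r(h,1)\oplus 0$ and the obvious character. By Lemma \ref{real}, with
the tensor factors interchanged, $\ell_{t_f}(X)$ is invertible if and only if
$1-Tf[X]$ is. This holds in both crossed products, and 1) follows.

Let now $B$ be unital, let $X$ be a tuple in $B$, and put $y=f[X]$. Assume
that $1-Ty$ is invertible in $(B\otimes D_0)\rtimes G$. We claim that there is
a $Z\in B$ such that
\begin{equation}\label{lmi}
Z>0\qquad\text{and}\qquad Z-y^*Zy>0 .
\end{equation}
If not, the Hahn--Banach theorem gives positive functionals $\omega_0$ on $B$
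and $\omega$ on $(B\otimes F)\rtimes G$, not both zero, such that
$$
\omega_0(Z)+\omega(Z)=\omega(y^*Zy),\qquad Z\in B .
$$
Then $\omega\neq 0$. In its GNS representation, with cyclic vector $\xi$, we
have $\|x\xi\|\leq\|xy\xi\|$ for all $x\in B$. Define a contraction $T$ by
$Txy\xi=x\xi$, $x\in B$, and by $T=0$ on $(By\xi)^\perp$. It commutes with
$B$, and so do the operators $T_g=u_gTu_g^*$. We have thus obtained a
representation of $(B\otimes D_0)\rtimes G$ in which $(1-Ty)\xi=0$. This
contradiction proves the claim.

Condition (\ref{lmi}) says that the tuple $X'=Z^{1/2}XZ^{-1/2}$ satisfies
$\|f[X']\|<1$. Conjugation changes neither admissibility nor the class, so 2)
follows by applying the claim to $M_N(B^+)$. For 3), apply it to
$C([0,1],M_N(B^+))$ to get a path $(Z_s)$ of solutions of (\ref{lmi}). The
solutions form a convex set for each $s$, and $1$ is a solution when $s$ is
near an endpoint. With a partition of unity we can therefore arrange that
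$Z_0=Z_1=1$.
\end{proof}

Finally, we need a supply of admissible tuples. The construction of $R(B)$
and $\Phi_B$ makes sense for reduced crossed products as well, and (\ref{mod})
still holds. So we may speak of tuples that are admissible in the reduced
sense, with classes $[X]_t^r\in K_1((B\otimes D_t)\rtimes_r G)$.

\begin{lem}\label{eta}
Let $a$ be a tuple in a suspension $A$. If $\ell_t(a)$ is invertible, then
$a$ is $t$-admissible and $\kappa_*[a]_t=0$. The same holds for reduced
crossed products.
\end{lem}
\begin{proof}
Put $L=\Phi_{A^+}(\ell_t(a))$. By (\ref{mod}),
$L^*L=\Phi_{A^+}(\ell_t(a)^*\ell_t(a))>0$. Hence $v=L(L^*L)^{-1/2}$ is an
isometry in $1+R(A)$, and $1-vv^*$ is a projection in the crossed product of
$A\otimes D_t$. That crossed product is a suspension, so the projection is
zero and $L$ is invertible. The map induced by $\kappa$ takes $L$ to $1$.
\end{proof}

\section{Proofs of the theorems}\label{s5}

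To pass from tuples to equivariant maps we use the standard correspondence
between gradings and actions, cf. \cite{Q}. For $Y=yu_g\in Bu_g$ and $k\in G$
set
$$
\langle Y\rangle_k=k(y)\otimes e_{k,kg}\in B\otimes\mathbb K_G .
$$
Then $\langle Y\rangle_k\langle Y'\rangle_l=\delta_{kg,l}\langle YY'\rangle_k$,
$\langle Y\rangle_k^*=\langle Y^*\rangle_{kg}$ and
$l(\langle Y\rangle_k)=\langle Y\rangle_{lk}$. We call a polynomial with
complex coefficients \emph{homogeneous} when it has no constant term and all
its monomials have the same $G$-degree.

\begin{lem}\label{zero}
Let $A_0$ be a $G$-algebra such that $K_0((A_0\otimes D)\rtimes G)=0$ for
every $G$-algebra $D$. Then $A_0$ is isomorphic to $0$ in $E^G$.
\end{lem}
\begin{proof}
Set $A=S\otimes A_0$, so that $K_1((A\otimes D)\rtimes G)=0$ for all $D$, and
let $a$ be a generating tuple in $A$. We begin by writing
$A\otimes\mathbb K_G$ as an inductive limit, in the manner of Blackadar's
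shape systems, \cite{Bl}. Let $f_1,f_2,\dots$ run through the homogeneous
polynomials with coefficients in $\mathbb Q+i\mathbb Q$, with repetitions
allowed, such that $f_j$ involves only $z_1,\dots,z_{2j}$. Say that
$(Y_1,\dots,Y_{2n})$, where $Y_i\in Bu_{g_i}$, is \emph{$n$-soft} when
\begin{equation}\label{soft}
Y_{2j}=Y_{2j-1}^*,\qquad \|Y_{2j}\|\leq 2,\qquad
\|f_j[Y]\|\leq\|f_j[a]\|+\frac1n
\end{equation}
for $j\leq n$. Let $U_n$ be the universal $G$-algebra generated by the
coefficients of an $n$-soft tuple $Y^{(n)}$. Let
$A_n\subseteq U_n\otimes\mathbb K_G$ be the closed span of the elements
$\langle f[Y^{(n)}]\rangle_k$, where $k\in G$ and $f$ is a homogeneous
polynomial in $z_1,\dots,z_{2n}$. This is a $G$-algebra, and the natural maps
$U_n\to U_{n+1}\to A$ induce equivariant $*$-homomorphisms
$A_n\to A_{n+1}\to A\otimes\mathbb K_G$. The resulting map
$\varinjlim A_n\to A\otimes\mathbb K_G$ is surjective because $a$ is
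generating. It is isometric on each of the blocks cut out by the multipliers
$1\otimes e_{k,k}$, because $\lim_n\|f_j[Y^{(n)}]\|=\|f_j[a]\|$ for all $j$.
Hence
\begin{equation}\label{limit}
\varinjlim A_n=A\otimes\mathbb K_G .
\end{equation}

Fix $n$. We will show that $A_n\to A_m$ is zero in $E^G$ for some $m>n$. Let
$\delta>0$. The tuple $a$ satisfies the strict inequalities
\begin{equation}\label{strict}
\|X_{2j}\|<\frac32,\qquad \|f_j[X]\|<\|f_j[a]\|+\frac1{2n},\qquad
\|1\pm i\delta h[X]\|<1+3\delta^2
\end{equation}
for $j\leq n$, where $h$ is either $z_{2j-1}+z_{2j}$ or $i(z_{2j-1}-z_{2j})$.
For any tuple $X$ the last of these imply that $\|\Imag h[X]\|\leq 3\delta$
for both choices of $h$, and hence that
$\|X_{2j-1}-X_{2j}^*\|\leq 6\delta$. We choose $\delta$ so small that every
tuple which satisfies (\ref{strict}) will satisfy (\ref{soft}), with strict
inequalities, once each $X_{2j}$ has been replaced by $X_{2j-1}^*$.

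Write (\ref{strict}) as one inequality $\|f[X]\|<1$, and put $t=t_f$. By Lemma
\ref{scale} and Lemma \ref{eta}, $a$ is $t$-admissible, and $[a]_t=0$ by our
assumption. By Lemma \ref{normal} and Lemma \ref{scale} there is a path
$X(s)$, $s\in[0,1]$, of tuples in some $M_N(A)$ which goes from $a\oplus 0$
to $0$ and satisfies (\ref{strict}).

Since $a$ is generating, we can approximate $X_{2j-1}(s)$, $j\leq n$,
uniformly by $q_{j,s}[a]$, where $s\mapsto q_{j,s}$ is a piecewise linear path
of matrices of homogeneous polynomials of $G$-degree $g_{2j-1}$, going from
$z_{2j-1}\oplus 0$ to $0$. If the approximation is good enough, the elements
$q_{j,s}[a]$ and their adjoints satisfy (\ref{soft}) with strict inequalities.
By (\ref{limit}) and Dini's theorem, the elements $q_{j,s}[Y^{(m)}]$ and their
adjoints are then $n$-soft for all $s$ when $m$ is large. They define a
homotopy of equivariant $*$-homomorphisms $U_n\to M_N(U_m)$. After tensoring
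with $\mathbb K_G$, it restricts to a homotopy of maps $A_n\to M_N(A_m)$ from
the connecting map, placed in a corner, to zero.

Consequently the inverse systems $E^G(A_n,B)$ and $E^G(S\otimes A_n,B)$ have
vanishing $\varprojlim$ and $\varprojlim^1$ for every $B$. It follows from
(e2) and (\ref{limit}) that $A\otimes\mathbb K_G$ is zero in $E^G$, and
therefore so is $A_0$.
\end{proof}

\begin{thm}\label{THM1}
Let $G$ be a countable discrete group. The full assembly map
$$
\mu:K_*^{\rm top}(G,D)\to K_*(D\rtimes G)
$$
is an isomorphism for every separable $G$-$C^*$-algebra $D$ if and only if
the Dirac morphism is invertible in $E^G$.
\end{thm}
\begin{proof}
The condition is sufficient by (k2) and (e1). For the converse, note that up
to isomorphisms in $KK^G$ the element $\alpha$ is the class of an equivariant
$*$-homomorphism, cf. \cite{MN}. Let $A_0$ be its mapping cone. If $\mu$ is
always an isomorphism, the Puppe sequence and (k2) show that
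$K_*((A_0\otimes D)\rtimes G)=0$ for all $D$. By Lemma \ref{zero}, $A_0$ is
zero in $E^G$, and the Puppe sequence in $E^G$ shows that $\alpha$ is
invertible there.
\end{proof}

To produce an element of $KK^G$ we need completely positive maps. They will
come from the lifting theorem of Effros and Haagerup, \cite{EH}: an extension
of a separable $C^*$-algebra by a nuclear ideal has a completely positive
contractive section, provided it stays exact under the minimal tensor product
with $\mathbb B(\ell^2)$. This is where the reduced crossed product enters.

\begin{lem}\label{exist}
Let $B$ be a $G$-algebra such that $B\rtimes_r G$ is nuclear, and let
$$
\tau_D:K_1((S\otimes D)\rtimes_r G)\to K_1((B\otimes D)\rtimes G)
$$
be homomorphisms which are natural for equivariant $*$-homomorphisms in $D$.
Let $y_n\in K_1((S\otimes D_n)\rtimes G)$, $n=1,2,\dots$, be given, and let
$y_n^r$ be their images in the reduced groups. There is then a
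$\beta\in KK^G(S,B)$ such that $\beta_*(y_n)=\tau_{D_n}(y_n^r)$ for all $n$.
\end{lem}
\begin{proof}
Let $a$ be a generating tuple in $S$. It generates
$S\rtimes_r G=S\otimes C_r^*(G)$. We first choose the tests.

The class $y_n$ is represented by an invertible element
$1-\sum_ia_i\boxtimes b_i$, where $b$ is a tuple in some $M_N(D_n)$ with
finitely many non-zero terms. The embedding $D_n\to M_N(D_n)^+$ induces
injective maps on the $K$-groups in question. We may therefore assume that
$y_n=[\ell_{t'_n}(a)]$ for a test $t'_n$ with underlying algebra $D_n$.

Let $E_k\subseteq(S\otimes C_r^*(G))^+$ be the span of the monomials of length
at most $k$ in $a_1,\dots,a_k$, and choose polynomials $q_1,\dots,q_d$ such
that $q_1[a],\dots,q_d[a]$ is a basis of $E_k$. The $d$-tuples of scalar
matrices $(c_j)$, of all sizes, for which $\|\sum_jq_j[a]\otimes c_j\|\leq 1$
are uniformly bounded. Let $(\widehat c_j)$ be the direct sum of a countable
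dense set of them, and put $\widehat f_k=\sum_j\widehat c_jq_j$. Then
$\|\widehat f_k[a]\|_r\leq 1$, because the reduced crossed product by a
trivial action is a minimal tensor product. For any tuple $X$, the completely
bounded norm of the map $q_j[a]\mapsto q_j[X]$ on $E_k$ is at most
$\|\widehat f_k[X]\|$.

Make a list of the polynomials $(1-1/l)\widehat f_k$, $k,l\geq 1$, and of all
polynomials $f$ over $\mathbb Q+i\mathbb Q$ with $\|f[a]\|_r<1$. Let $f_n$ be
the direct sum of the first $n$ entries, and set
$$
t_n=\bigoplus_{j\leq n}\left(t_{f_j}\oplus t'_j\right).
$$
By Lemma \ref{scale} and Lemma \ref{eta} we have classes $[a]^r_{t_n}$ which
are annihilated by $\kappa_*$ and are compatible under (h3). By naturality
the same is true of the classes $\tau([a]^r_{t_n})$. Lemma \ref{normal} and
Lemma \ref{scale} give $t_n$-admissible tuples $X(n)$ in matrix algebras over
$B$ such that
$$
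[X(n)]_{t_n}=\tau([a]^r_{t_n}),\qquad \|f_n[X(n)]\|<1 .
$$
Since $[X(n+1)]_{t_n}=[X(n)]_{t_n}$, the same lemmas give a path $X(s)$,
$s\in[n,n+1]$, of $t_n$-admissible tuples in a matrix algebra over $B$ with
$\|f_n[X(s)]\|<1$. Together these form a path $X(s)$, $s\in[1,\infty)$, of
tuples in $\mathbb K\otimes B$. Naturality of $\tau$ with respect to (h3),
(h1) and the embeddings behind (\ref{corner}) shows that
\begin{equation}\label{value}
[\ell_{t'_n}(X(s))]=\tau_{D_n}(y_n^r),\qquad s\geq n .
\end{equation}

Put $J=(\mathbb K\otimes B)\rtimes_r G$, which is nuclear. By the choice of the
list, each $X_i(\cdot)$ is bounded and
$\limsup_{s\to\infty}\|f[X(s)]\|\leq\|f[a]\|_r$ for every complex polynomial
$f$. Hence $a_i\mapsto X_i(\cdot)$ defines a homomorphism
$$
\varphi:S\otimes C_r^*(G)\to C_b([1,\infty),J)/C_0([1,\infty),J)
$$
whose unital extension is contractive. It is therefore a $*$-homomorphism.
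For large $s_0$, the map which sends $q_j[a]$ to the function
$s\mapsto q_j[X(\max\{s,s_0\})]$ lifts this unital extension on $E_k$, and its
completely bounded norm is as close to $1$ as we like. Since $\bigcup_kE_k$ is
dense, the extension of $S\otimes C_r^*(G)$ by $C_0([1,\infty),J)$ determined
by $\varphi$ stays exact under all minimal tensor products. By \cite{EH},
$\varphi$ has a completely positive contractive lift
$(\lambda_s)_{s\in[1,\infty)}$.

We make the lift equivariant by keeping only its diagonal part, a device due
to Haagerup, \cite{Ha}. Let $\mathbb E:J\to\mathbb K\otimes B$ be the canonical
conditional expectation, and define
$\psi_s:S\otimes\mathbb K_G\to\mathbb K\otimes B\otimes\mathbb K_G$ by
$$
\psi_s(x\otimes e_{g,h})=
\mathbb E\left(u_g\lambda_s(xu_{g^{-1}h})u_h^*\right)\otimes e_{g,h}.
$$
This map is equivariant. It is a completely positive contraction, being
composed of the $*$-homomorphism
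$x\otimes e_{g,h}\mapsto xu_{g^{-1}h}\otimes e_{g,h}$, the map
$\lambda_s\otimes\id$, conjugation by $\sum_gu_g\otimes e_{g,g}$ and
$\mathbb E\otimes\id$. For every homogeneous polynomial $f$ and every $k\in G$
we have
\begin{equation}\label{asym}
\lim_{s\to\infty}
\left\|\psi_s(\langle f[a]\rangle_k)-\langle f[X(s)]\rangle_k\right\|=0 ,
\end{equation}
so $(\psi_s)$ is an asymptotic homomorphism in the sense of \cite{CH}.

For $s_0\geq 1$ let $\mathcal E_{s_0}$ be the $G$-algebra of pairs $(x,\xi)$,
where $x\in S\otimes\mathbb K_G$ and
$\xi:[s_0,\infty)\to\mathbb K\otimes B\otimes\mathbb K_G$ is continuous with
$\lim_{s\to\infty}\|\xi(s)-\psi_s(x)\|=0$. The projection $\rho$ onto the first
coordinate has an equivariant completely positive contractive section and an
equivariantly contractible kernel, so it is invertible in $KK^G$. Define
$$
\beta=[\ev_{s_0}]\circ[\rho]^{-1}\in
KK^G(S\otimes\mathbb K_G,\mathbb K\otimes B\otimes\mathbb K_G)=KK^G(S,B).
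$$
By homotopy invariance $\beta$ does not depend on $s_0$. By (\ref{asym}), the
elements $(\langle a_i\rangle_1,\langle X_i(\cdot)\rangle_1)u_{g_i}$ form a
tuple in $\mathcal E_{s_0}$. Its pencil with respect to $t'_n$ is invertible
modulo the functions which vanish at infinity, because $\ell_{t'_n}(a)$ is
invertible. Hence it is invertible when $s_0$ is large. Its class is taken to
$y_n$ by $\rho$ and to $[\ell_{t'_n}(X(s_0))]$ by $\ev_{s_0}$. Thus
$\beta_*(y_n)=\tau_{D_n}(y_n^r)$ by (\ref{value}).
\end{proof}

\begin{thm}\label{THM2}
A countable discrete group $G$ has a dual Dirac morphism in $KK^G$ if and only
if the reduced assembly maps
$$
\mu_r:K_0^{\rm top}(G,D)\to K_0(D\rtimes_r G)
$$
have left inverses which are natural for equivariant $*$-homomorphisms between
separable $G$-$C^*$-algebras $D$.
\end{thm}
\begin{proof}
A dual Dirac morphism induces such left inverses by (k2). Assume conversely
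that they exist. After suspension they give natural homomorphisms
$$
\tau_D:K_1((S\otimes D)\rtimes_r G)\to K_1((S\otimes P\otimes D)\rtimes G),
$$
and by Lemma \ref{nuclear} we can apply Lemma \ref{exist} with $B=S\otimes P$.

Let $H\subseteq G$ be a finite subgroup. By Green's imprimitivity theorem and
the Green--Julg theorem there is an isomorphism
$$
K_1\left((S\otimes A\otimes c_0(G/H))\rtimes G\right)=KK^H(\mathbb C,A),
$$
which is natural for $KK^G$-morphisms in $A$. The full and the reduced crossed
products agree here. Let $y_H$ be the class which corresponds to
$1\in KK^H(\mathbb C,\mathbb C)$. By (k1) the assembly map with coefficients
$c_0(G/H)$ is an isomorphism, so $\tau$ is its inverse and
$\alpha_*\tau(y_H)=y_H$.

As $G$ has only countably many finite subgroups, Lemma \ref{exist} gives a
$\beta\in KK^G(S,S\otimes P)=KK^G(\mathbb C,P)$ such that
$\beta_*(y_H)=\tau(y_H)$ for all $H$. Then $(\alpha\circ\beta)_*(y_H)=y_H$,
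which means that $\alpha\circ\beta$ restricts to
$1\in KK^H(\mathbb C,\mathbb C)$. By (k1), $\beta\circ\alpha$ is invertible
over every finite subgroup, and hence in $KK^G(P,P)$. So
$(\beta\circ\alpha)^{-1}\circ\beta$ is a dual Dirac morphism.
\end{proof}

\begin{cor}\label{cor}
Every countable discrete group which satisfies the Baum--Connes conjecture
with coefficients has a $\gamma$-element.
\end{cor}
\begin{proof}
Apply Theorem \ref{THM2} to the maps $\mu_r^{-1}$.
\end{proof}

\end{document}
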